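# Mumford's conjecture for Chow rings and the classification of semisimple Chow field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stable rational Chow ring of the moduli space of curves, defined as an inverse limit over the genus, is the polynomial ring on the κ classes. The proof is algebro-geometric. Combined with Harer stability, it gives a new proof of Mumford's conjecture in cohomology. We deduce that the Givental–Teleman classification holds for semisimple field theories with values in Chow rings, answering a question of Pandharipande.

## 1. Introduction

We work over $\mathbb C$. Chow rings $A^*$ and cohomology have rational coefficients.

### Background

Faber and Pandharipande [FP] study the Chow rings of moduli spaces of curves through tautological classes and their integrals against $\lambda_g$ and $\lambda_g\lambda_{g-1}$. Behind this programme lies a question going back to Mumford [Mu]: must the classes that arise naturally in every genus be tautological? In cohomology, two theorems answer it.

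* The cohomology of $M_g$ stabilizes (Harer [H]), and the limit is $\mathbb Q[\kappa_1,\kappa_2,\dots]$. This is Mumford's conjecture, proved by Madsen and Weiss [MW]. Their proof and later ones, such as [B], are homotopy-theoretic.
* Every semisimple cohomological field theory is given by Givental's formula, and so is tautological (Teleman [T]).

Much less is known for Chow rings. They are tautological in codimension one and for small genus; see the survey [L]. Canning and Larson [CL] proved a stabilization theorem for Hurwitz spaces of degree at most five, and note that no analogue is known for $M_g$. Givental's formula holds in Chow for theories accessible by torus localization [Gi, J]. Pandharipande asked whether it holds for all semisimple Chow field theories [P, §1.4].

### Results

Let $M^1_{g,n}$ be the moduli space of smooth genus $g$ curves with distinct points $p_0,\dots,p_n$ and a nonzero tangent vector at $p_0$. Topologically it classifies surfaces with one boundary circle and $n$ marked points. It is a $\mathbb G_m$-bundle over $M_{g,n+1}$, so $A^*(M^1_{g,n})=A^*(M_{g,n+1})/(\psi_0)$.

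Attaching a fixed smooth two-pointed curve of genus one at $p_0$ defines a map
$$\iota:\overline M_{g,n+1}\to\overline M_{g+1,n+1}.$$
Let $V$ be a smooth variety or a product of moduli stacks of stable curves. As we check in §2, $\iota^*$ induces the Chow version of Harer's stabilization map,
$$s:A^*(M^1_{g+1,n}\times V)\to A^*(M^1_{g,n}\times V).$$
Put $\Lambda_n=\mathbb Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]$, and let
$$\Theta_g:\Lambda_n\otimes A^*(V)\to A^*(M^1_{g,n}\times V)$$
be the natural map.

**Theorem 1.** *Fix $n\ge0$.*

*(a) Let $g\ge2$. For all sufficiently large $h$, the graph of $\iota^h:M^1_{g,n}\to\overline M_{g+h,n+1}$ is rationally equivalent to a finite sum $\sum_j P_j\times z_j$, with $P_j\in\Lambda_n$ and $z_j\in A^*(\overline M_{g+h,n+1})$. Consequently, for every $V$, the image of $s^h$ in $A^*(M^1_{g,n}\times V)$ equals the image of $\Theta_g$.*

*(b) Let $k\geq 0$. For all sufficiently large $g$, the map $\Theta_g$ is injective in degrees $\le k$ for every $V$.*

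*In particular, taking the limit in each degree,*
$$\varprojlim_g A^*(M^1_{g,n})=\mathbb Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n].$$

The proof uses neither [H] nor [MW], so it gives a new route to the cohomological theorem.

**Corollary 2 (Madsen–Weiss).** *The stable rational cohomology of $M_g$ is $\mathbb Q[\kappa_1,\kappa_2,\dots]$.*

*Proof.* Let $g\gg k$ and $h\gg g$. Restriction $H^k(\overline M_{g+h})\to H^k(M_{g+h})$ is surjective; Pikaart [Pi] deduced this from Harer stability. The stabilization map $H^k(M_{g+h})\to H^k(M^1_{g,0})$ is an isomorphism [H]. Smoothing the new nodes shows that the composite is pullback along $\iota^h$ followed by the map forgetting $p_0$. By Theorem 1(a), its image consists of κ polynomials. These are stably independent [Mi, Mo]. ∎

**Theorem 3.** *Let $\Omega$ be a semisimple Chow field theory with unit, with topological part $\omega$. There is a unique symplectic $R$-matrix such that $\Omega=R.\omega$ in the Chow rings of all $\overline M_{g,n}$. In particular, $\Omega$ is tautological.*

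For example, the Chern characters of the Verlinde bundles form such a theory, so the formula of [MOPPZ] holds in Chow. Theorem 3 also characterizes the Hodge classes. By Mumford's formula [Mu], the rank one theories with unit and trivial topological part are exactly $\exp(\sum_k t_k\,\mathrm{ch}_{2k-1}(\mathbb E))$.

Like the theorem of Madsen and Weiss, Theorem 1 computes a limit. We do not prove Harer stability for Chow groups, that is, injectivity of $s$ on $A^k$ for $g\gg k$. So we do not claim that $A^k(M_g)$ is tautological for an individual large $g$.

### Method

A plane model of a general curve has too many singularities for them to impose independent conditions. We add a component of very large degree that meets the model only at $p_0$, and normalize only the original singularities. The resulting curve has two properties.

1. It can be moved by rational families to the original curve with a constant tail attached (§3).
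2. It lies in a Severi variety whose assigned singularities do impose independent conditions. The Chow groups of this variety are spanned by singularity loci (§4), and these pull back to tautological classes (§5).

Diaz and Harris [DH] studied divisors on Severi varieties through such loci. Part (b) comes from the $\lambda_g\lambda_{g-1}$ evaluation (§6). The proof of Theorem 3 (§7) adapts Teleman's stratification argument.

## 2. Stabilization

We use intersection theory as in [Fu, EG]. The κ classes are those of Arbarello and Cornalba, which are additive under gluing.

Write $\xi_\Gamma:\overline M_\Gamma\to\overline M_{g,n+1}$ for the gluing map of a stable graph $\Gamma$. The excess intersection formula [GP, Appendix A] expresses $\xi_{\Gamma'}^*\xi_{\Gamma*}$ as a sum over common degenerations. Each edge shared by $\Gamma$ and $\Gamma'$ contributes a factor $-\psi-\psi'$.

The node created by $\iota$ contributes $-\psi_0$. Therefore
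$$\iota^*\psi_0=0,\qquad \iota^*\xi_{\Gamma*}\beta\equiv\xi_{\Gamma^-*}\,\iota^*\beta\pmod{\psi_0}.\tag{1}$$
Here $\Gamma^-$ is obtained by lowering by one the genus of the vertex carrying $p_0$. The right side is zero if this does not give a stable graph. The same formulas hold after taking products with $V$. By excision, $s$ is well defined, and $s\circ\Theta_{g+1}=\Theta_g$.

Any $T\in\overline M_{h,2}$ defines a gluing map $\iota_T$. The class of its graph depends only on the class of $T$ in $A_0(\overline M_{h,2})$. All points of $\overline M_{1,2}$ are rationally equivalent, and all curves whose components are rational lie in the image of $\overline M_{0,2h+2}$. Hence:

$(*)$ *If all components of $T$ are rational, the graphs of $\iota_T$ and $\iota^h$ are rationally equivalent.*

It suffices to prove Theorem 1(a) for one value of $h$, since we can then push forward by $1\times\iota$. Throughout §§3–5, fix $g\ge2$ and $n\geq 0$, and put
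$$d=2g+1,\qquad\delta=\binom{d-1}2-g,\qquad N=2\delta+d,\qquad e=4\delta+2N(n+2\delta)+1.$$
Define $h$ by $g+h=\binom{e-1}2-\delta$, and write $\overline M=\overline M_{g+h,n+1}$.

## 3. Reduction to a Severi variety

### 3.1. A characteristic class

Let $\mathcal U$ be the stack of connected reduced projective curves $X$ of arithmetic genus $g+h$ with planar singularities, together with distinct smooth points $p_0,\dots,p_n$ such that $\omega_X(\sum p_i)$ is ample.

Reduced local complete intersection curves are unobstructed, so $\mathcal U$ is smooth. Pluricanonical embeddings exhibit it as an increasing union of open quotient stacks. It contains $\overline M$ as an open substack.

Extend the diagonal cycle of $\overline M\times\overline M$ to $\mathcal U\times\overline M$ by taking its closure. Since $\mathcal U$ is smooth, we can pull this cycle back. Every family $X\to B$ in $\mathcal U$ over a smooth variety thus has a class
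$$\gamma(X)\in A^*(B\times\overline M),$$
compatible with base change. For a family of stable curves, $\gamma(X)$ is the class of the graph of the moduli map.

**Lemma 4.** *Let $W$ be open in an affine space, and let $X$ be a family in $\mathcal U$ over $B\times W$. For a morphism $w:B\to W$, the class $\gamma((1,w)^*X)$ is independent of $w$.*

*Proof.* The pullback $A^*(B\times\overline M)\to A^*(B\times W\times\overline M)$ is surjective. ∎

### 3.2. The Severi variety

Use coordinates $[x:y:1]$ on $\mathbb A^2\subset\mathbb P^2$, and put $o=[1:1:0]$. Let $\mathcal P$ parametrize objects $(X,p_0,\dots,p_n)$ of $\mathcal U$ with a finite map $f:X\to\mathbb P^2$ satisfying the following conditions.

1. The image is a reduced curve $X'$ of degree $e$ avoiding $[0:1:0]$, and $X$ is the normalization of $X'$ at some of its singular points in $\mathbb A^2$.
2. We have $f(p_0)=o$, and $f(p_i)\in\mathbb A^2$ for $i\ge1$.
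3. The function $x$ has ramification index at most $d$ at each *special point*. The special points are $p_1,\dots,p_n$ and the points lying over the normalized singularities.

Normalize the equation $G(x,y)$ of $X'$ to be monic in $y$. Let $X^\circ$ be the set of smooth points of $X$ over $\mathbb A^2$. The conductor of $X\to X'$ is an effective divisor $\mathfrak c=\sum c_q\,q$ on $X^\circ$ of degree $2\delta$. Its support is the set where $f|_{X^\circ}$ fails to be injective or fails to be an immersion. Adjunction gives, for $q\in X^\circ$,
$$\operatorname{ord}_qG_y=c_q+\operatorname{ord}_q dx,\qquad \operatorname{ord}_qG_x=c_q+\operatorname{ord}_q dy.\tag{2}$$

Apart from $f(p_0)=o$, the conditions above are open in the stack of maps. The objects have no automorphisms, so $\mathcal P$ is an algebraic space. It is separated: over a smooth curve, the total space of $X$ is Cohen–Macaulay and finite over that of $X'$, so it is determined by its restriction to the complement of finitely many points.

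We replace $\mathcal P$ by an open subspace of finite type containing the image of the map constructed next. It is then quasi-finite over the space of tuples $(G,f(p_1),\dots,f(p_n))$, and hence quasi-projective.

### 3.3. The construction

Write $C$ for the universal curve over $M^1_{g,n}$ and its pullbacks. Write $p$ for its point carrying the tangent vector, and put $C^\circ=C\setminus p$.

Let $S\to M^1_{g,n}$ parametrize pairs of regular functions $x,y$ on $C^\circ$ with poles of orders $d$ and $d-1$ at $p$, both with leading coefficient $1$ with respect to the tangent vector. Since $d-2=2g-1$, Riemann–Roch shows that $S$ is a torsor under a vector bundle.

**Proposition 5.** *There is a morphism $S\to\mathcal P$ whose family $X$ has the following properties.*

*(i) $C^\circ$ is open in $X^\circ$ and contains all the special points, and $f|_{C^\circ}=(x,y)$.*

*(ii) $\gamma(X)$ is the class of the graph of $S\to M^1_{g,n}\xrightarrow{\iota^h}\overline M$.*

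*Proof.* The function $u=y/x$ is a local coordinate at $p$. Thus $[x:y:1]$ maps $C$ birationally onto a plane curve $C'$ of degree $d$. This curve meets the line at infinity only at $\infty=[1:0:0]$, and $C\to C'$ is an isomorphism near that point. The equation $F$ of $C'$ is the characteristic polynomial of $y$ over $\mathbb C[x]$. Its part of top degree is $y^d$.

Let $Y$ be the projective curve of degree $e-d$ with equation
$$1+(y^{e-2d}-x^{e-2d})F(x,y)=0.$$
It is smooth along the line at infinity, and hence reduced. It passes through $o$ and through $\infty$, where it has the same tangent line as $C'$. It is disjoint from $C'$ in $\mathbb A^2$. So $C'\cap Y$ is the subscheme $u^b=0$ at $\infty$ of either curve, where $b=d(e-d)$.

Given two curves with local coordinates at chosen smooth points, write $X_1\cup_bX_2$ for their union glued along $\operatorname{Spec}\mathbb C[u]/(u^b)$. This construction works in flat families and creates the planar singularity $v(v-u^b)=0$.

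Put $X=C\cup_bY$, marked by $p_0=o\in Y$ and $p_1,\dots,p_n\in C$. It is the normalization of $C'\cup Y$ at the singular points of $C'$, and its dualizing sheaf is ample. Since $x$ has degree $d$ on $C$, we obtain a morphism $S\to\mathcal P$ satisfying (i).

For (ii) we apply Lemma 4 three times.

*Making $Y$ constant.* Consider plane curves of degree $e-d$ through $\infty$ and $o$ whose equation is monic in $y$. Those that are reduced, are smooth at both points, and have $u$ as a local coordinate at $\infty$ form an open subset $W$ of an affine space. The curves $C\cup_bY$ form a family in $\mathcal U$ over $S\times W$. We may therefore replace $Y$ by a fixed irreducible nodal rational curve $Y_0\in W$.

*Separating $C$ from the tangency.* Let $a$ be a coordinate on $\mathbb A^1$, and blow up $C\times\mathbb A^1$ along $p\times0$. The function $u/a$ is a relative coordinate along the strict transform of $p\times\mathbb A^1$. Use it to glue on $Y_0$. At $a=1$ we have $C\cup_bY_0$. At $a=0$ we have $C$ attached by a node to the constant curve $\mathbb P^1\cup_bY_0$.

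*Splitting the tangency.* Choose a coordinate $v$ on the normalization of $Y_0$ vanishing at the gluing point, and a polynomial $\rho$ with $v\equiv\rho(u)\pmod{u^b}$. Glue $\mathbb P^1$ to $Y_0$ along the subscheme $u^b=a$, embedded in $Y_0$ by $\rho$. With $C$ attached, this is a family in $\mathcal U$ for $a$ in a Zariski neighbourhood of $0$. For $a\ne0$, the tail is a stable curve $T\in\overline M_{h,2}$ with two rational components.

Thus $\gamma(X)$ is the class of the graph of $\iota_T$. Now apply $(*)$. ∎

## 4. The Chow groups of the Severi variety

### 4.1. Deformations

Let $\mathcal N_f$ be the normal sheaf of $f$. It equals $f^*\mathcal O(e)$ where $f$ is an embedding, and $f^*T_{\mathbb P^2}/T_X$ on the smooth locus of $X$. Deformations of $(X,f)$ have tangent space $H^0(\mathcal N_f)$ and obstructions in $H^1(\mathcal N_f)$.

**Lemma 6.** *$\mathcal P$ is smooth of pure dimension $\binom{e+2}2-2-\delta+n$. If $D$ is an effective divisor on $X^\circ$ of degree at most $2N(n+2\delta)$, the tangent space of $\mathcal P$ surjects onto $H^0(\mathcal N_f\otimes\mathcal O_D)$.*

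*Proof.* Let $\mathfrak r$ be the divisor of zeros of $df$ on $X^\circ$. Then $\mathfrak r\le\mathfrak c$. By (2), the map $dG$ sends $\mathcal N_f$ onto $f^*\mathcal O(e)(-\mathfrak c-\mathfrak r)$, with torsion kernel of length $\deg\mathfrak r$.

Let $D'\ge\mathfrak c$ be a divisor of degree at most $e$ in the smooth locus of $X$. Then $f_*\mathcal O_X(-D')$ is the ideal in $\mathcal O_{X'}$ of a finite scheme $Z$ of length $\deg D'-\delta$. There is an exact sequence
$$0\to\mathcal O_{\mathbb P^2}\to I_Z(e)\to f_*\big(f^*\mathcal O(e)(-D')\big)\to0.$$
A scheme of length at most $e+1$ imposes independent conditions on forms of degree $e$. Hence $H^1(f^*\mathcal O(e)(-D'))=0$.

Take $D'=\mathfrak c+\mathfrak r+p_0+D$. It follows that $H^1(\mathcal N_f)=0$ and that $H^0(\mathcal N_f)$ surjects onto $H^0(\mathcal N_f\otimes\mathcal O_{p_0+D})$. Moreover,
$$h^0(\mathcal N_f)=\chi(f^*\mathcal O(e)(-\mathfrak c))=\binom{e+2}2-1-\delta.$$
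Passing through $o$ imposes one independent condition, and $p_1,\dots,p_n$ add $n$ parameters. ∎

### 4.2. Types of singularities

Fix $l$ with $n\le l\le n+2\delta$, and integers $1\le m_1,\dots,m_l\le d$. Consider tuples $\phi$ of Puiseux branches
$$\phi_i(t)=(x_i+t^{m_i},\,y_i(t)),\qquad x_i\in\mathbb C,\quad y_i\in\mathbb C[[t]].$$
Put
$$\nu_i=\sum_{(j,\zeta)\ne(i,1)}\operatorname{ord}_t\big(y_i(t)-y_j(\zeta t^{m_i/m_j})\big),\qquad c_i=\nu_i-m_i+1\ \geq 0,$$
where the sum runs over $j$ with $x_j=x_i$ and $\zeta$ with $\zeta^{m_j}=1$.

When these numbers are finite, $\phi$ parametrizes a reduced plane curve germ at finitely many points. Factoring its equation into Puiseux roots shows that $\nu_i$ is the order along $\phi_i$ of the $y$-derivative of the equation. By (2), the $c_i$ are its conductor exponents.

Call $\phi$ *admissible* if $\sum c_i=2\delta$ and $c_i>0$ for all $i>n$. In that case every $\nu_i<N$. A difference of Puiseux roots belonging to branches $i$ and $j$ contributes to both $\nu_i$ and $\nu_j$. Its order is therefore unchanged when $y_i$ and $y_j$ are altered by multiples of $t^N$. So admissibility, and the numbers $\nu_i$ of an admissible tuple, depend only on the truncation
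$$(x_i,\ y_i\bmod t^N)_{i}\in\mathbb A^{l(N+1)}.$$

Stratify this affine space by the arrangement of hyperplanes $w=0$ and $w=\zeta w'$, where $w,w'$ are distinct coordinates and $\zeta^{d!}=1$. Each stratum is open in a linear subspace. The admissible locus is a union of strata, and the $\nu_i$ are constant on each of them. A *type* is an admissible stratum $L$, together with its data $l,m_1,\dots,m_l$. There are finitely many types.

Now take a point of $\mathcal P$ and distinct points $q_1,\dots,q_l\in X^\circ$, with $q_i=p_i$ for $i\le n$. Suppose $x$ has ramification index $m_i$ at $q_i$, and let $\phi$ be the tuple of branches of $f$ at these points. Then $c_i\le c_{q_i}$, with equality if $\phi$ includes all branches through $f(q_i)$. Since $\deg\mathfrak c=2\delta$, we obtain:

$(**)$ *The tuple $\phi$ is admissible if and only if $q_1,\dots,q_l$ are exactly the special points.*

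### 4.3. The class of a type

Let $X^\circ\to B$ be a smooth family of curves, not necessarily proper, over a smooth variety. Suppose it has disjoint sections $p_1,\dots,p_n$. Let $B_l$ be its $(l-n)$-fold fibre power. We write points of $B_l$ as $(q_1,\dots,q_l)$, with $q_i=p_i$ for $i\le n$. Let $\mathcal E\to B_l$ be the vector bundle with fibre
$$H^0(\mathcal O_D)^{\oplus2},\qquad D=(N+d)(q_1+\dots+q_l).$$
Its points are jets $(x,y)$ of maps to $\mathbb A^2$. A map $f:X^\circ\to\mathbb A^2$ gives a section $j_f$ of $\mathcal E$.

For a type $L$, let $\widetilde Q_L$ parametrize the following data:

* a point of $\mathcal E$ where the $q_i$ are distinct and $x$ has ramification index $m_i$ at $q_i$;
* choices of the roots $t_i=(x-x(q_i))^{1/m_i}$ for which the truncated branches lie in $L$.

The jets determine these truncations because $m_i\le d$. For fixed $x$ and $t_i$, truncation is a surjective linear function of $y$. Hence $\widetilde Q_L$ is a fibre bundle over the locus of distinct points, with smooth irreducible fibres. It maps to $\mathcal E$ with finite fibres. The closure $Q_L\subset\mathcal E$ of its image has codimension
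$$\sum_i(m_i-1)+l(N+1)-\dim L.\tag{3}$$

This construction is local on the curve and invariant under changes of coordinate. Closures of constructible sets can be computed analytically. So, in relative analytic coordinates vanishing along the $p_i$, the variety $Q_L$ is locally the product of $B$ with a fixed analytic set. In particular, the cycle $[Q_L]$ is compatible with base change.

**Lemma 7.** *If $j_f(q_1,\dots,q_l)\in Q_L$ and $i>n$, then either $df(q_i)=0$, or $f(q_i)=f(q_j)$ for some point $q_j\ne q_i$.*

*Proof.* Suppose not, and approximate the given jet by points of $\widetilde Q_L$. Near each distinct limit point, represent the approximating jets by their Hermite interpolation polynomials. These converge to a Taylor polynomial of $f$ of order at least one. So they are eventually injective immersions on a fixed small disc around $q_i$. The values at points converging to the other $q_j$ stay away from $f(q_i)$.

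Thus the $i$-th approximating branch is smooth and meets no other branch. This contradicts $c_i>0$. ∎

Apply this to the universal family over $\mathcal P$. The support of the conductor is finite over $\mathcal P$, so by Lemma 7 the projection $\pi:j_f^{-1}(Q_L)\to\mathcal P$ is finite. Define
$$\mu_L=\pi_*\,j_f^![Q_L]\in A^*(\mathcal P).$$
By [Fu, Chapter 6], its pullback to $S$ is given by the same formula for the family over $S$.

Let $\mathcal P_L$ be the pullback of $\widetilde Q_L$ along $j_f$. By $(**)$, it parametrizes points of $\mathcal P$ with an ordering of the unmarked special points and choices of the $t_i$, such that the truncated branches lie in $L$.

**Lemma 8.** *The image of $\mathcal P_L$ is dense in $j_f^{-1}(Q_L)$. If nonempty, $\mathcal P_L$ is smooth of the expected dimension*
$$\dim L+\binom{e+2}2-2-\delta-\sum_i(N+m_i-1).\tag{4}$$

*Proof.* Work in a small analytic neighbourhood $U$ of any point of $B_l$, where $B=\mathcal P$. The $q_i$ may coincide. Choose relative coordinates near the distinct points among them, with values in a disjoint union of discs $\mathbb D$. Then $\mathcal E$ is pulled back from the corresponding jet bundle $\mathcal E_{\mathbb D}\to\mathbb D^l$, and $j_f$ gives a map $U\to\mathcal E_{\mathbb D}$.

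Let $K$ be a neighbourhood of the identity in the space of polynomial coordinate changes of some large bounded degree. Applying these changes gives a map
$$K\times U\to\mathcal E_{\mathbb D}.$$
We claim that it is a submersion. All the $q_i$, including the marked points, can be moved with $f$ fixed. This gives the directions in $\mathbb D^l$. The vertical tangent space is $H^0(f^*T_{\mathbb P^2}\otimes\mathcal O_D)$. Coordinate changes give the image of $H^0(T_X\otimes\mathcal O_D)$ in it. Deformations of $f$ give the quotient $H^0(\mathcal N_f\otimes\mathcal O_D)$, by Lemma 6. This proves the claim.

Pullback along a submersion preserves smoothness, codimension and closures. By invariance, the pullbacks of $\widetilde Q_L$ and $Q_L$ are locally $K\times\mathcal P_L$ and $K\times j_f^{-1}(Q_L)$. The dimension follows from (3) and Lemma 6. ∎

### 4.4. Generation

**Lemma 9.** *$\mathcal P_L$ is isomorphic to an open subset of an affine bundle over $L$.*

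*Proof.* Regard each $\phi\in L$ as a tuple of polynomial branches. Let $W_L$ be the space of pairs $(\phi,G)$ where $G$ has degree $e$, is monic in $y$, defines a curve through $o$, and satisfies
$$G(\phi_i(t))\equiv0\pmod{t^{N+\nu_i}}\qquad(1\le i\le l).\tag{5}$$

The germ parametrized by $\phi$ has total $\delta$-invariant $\frac12\sum c_i=\delta$, and $N+\nu_i\ge c_i$. Hence the ring homomorphism
$$\mathbb C[x,y]\to\prod_i\mathbb C[t]/(t^{N+\nu_i})$$
has cokernel of dimension $\delta$. So (5) says that $G$ vanishes on a scheme of length
$$\sum_i(N+\nu_i)-\delta=\delta+\sum_i(N+m_i-1)\le e-1.$$
This scheme, together with $o$ and $[0:1:0]$, imposes independent conditions in degree $e$. Therefore $W_L$ is an affine bundle over $L$ of total dimension (4).

At a point of $\mathcal P_L$, the true branch differs from its truncation by $O(t^N)$ in the $y$-coordinate. The derivative $G_y$ has order $\nu_i<N$ along it. Taylor's formula gives (5), so we have a morphism $\mathcal P_L\to W_L$.

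This morphism is injective. Indeed, $X$ is the normalization of $\{G=0\}$ at the points $\phi_i(0)$. Each pair $(q_i,t_i)$ corresponds to a Puiseux root of $G$, and this root is determined by its truncation because $\nu_i<N$.

An injective morphism between smooth complex varieties of the same pure dimension is an open immersion. ∎

**Proposition 10.** *For every $V$, the group $A^*(\mathcal P\times V)$ is spanned by the classes $\mu_L\times z$ with $z\in A^*(V)$.*

*Proof.* By (2), the conductor is a relative Cartier divisor, so $\mathfrak c+p_1+\dots+p_n$ is finite and flat over $\mathcal P$. Consider three invariants of a point of $\mathcal P$ in turn.

* The number $l$ of special points is semicontinuous. Over the reduced locus where it is constant, the special points form a finite étale cover.
* On that locus, $\sum m_i$ is semicontinuous. Where it is also constant, the orderings of the unmarked special points and the choices of the $t_i$ form a finite étale cover.
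* On that locus, the dimension of the stratum $L$ containing the truncated branches is semicontinuous. It is independent of the choices, because the hyperplane arrangement is invariant under changing them.

So $\mathcal P$ has a finite filtration by closed subsets such that all three invariants are constant on each successive difference. Each difference is the image of a finite surjection from a disjoint union of varieties $\mathcal P_L$.

By Lemma 9, $A_*(\mathcal P_L\times V)=[\mathcal P_L]\times A_*(V)$. Pushforward along a finite surjection is surjective on rational Chow groups. By excision, $A_*(\mathcal P\times V)$ is spanned by the classes $[Z_L]\times z$, where $Z_L$ is the closure of the image of a nonempty $\mathcal P_L$.

By Lemmas 8 and 9, $j_f^{-1}(Q_L)$ is irreducible of the expected dimension. So $\mu_L$ is a positive multiple of $[Z_L]$. ∎

## 5. Singularity classes are tautological

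**Proposition 11.** *The pullback of $\mu_L$ to $S$ lies in the image of $\Lambda_n$.*

*Proof.* By Proposition 5(i) and Lemma 7, we may compute the pullback using the family $C^\circ\to S$.

**Step 1: compactification.** Let $C_l$ be the $(l-n)$-fold fibre power of the proper curve $C\to S$, and put $q_0=p$. Extend $\mathcal E$ to the bundle $\widehat{\mathcal E}$ on $C_l$ with fibre
$$H^0(\mathcal O(dp)|_D)\oplus H^0(\mathcal O((d-1)p)|_D).$$
Let $\operatorname{pr}:\mathbf P\to C_l$ be its projective completion, with hyperplane class $\theta$. The pair $(x,y)$ defines a section $j$ of $\widehat{\mathcal E}\subset\mathbf P$. Let $\widehat Q$ be the closure of $Q_L$ in $\mathbf P$.

We claim that no $q_i$ with $i>n$ equals $p$ on $j^{-1}(\widehat Q)$. Argue as in Lemma 7. Near $p$, approximating jets are represented by pairs $(t^{-d}\alpha(t),\,t^{1-d}\beta(t))$, where $\alpha$ and $\beta$ converge to polynomials with nonzero constant terms. So $y/x$ is eventually an injective immersion on a fixed disc, while $x$ tends to infinity at the points converging to $p$. Again this contradicts $c_i>0$.

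Hence the pullback of $\mu_L$ is the pushforward to $S$ of $j^*[\widehat Q]\in A^*(C_l)$.

Let $R\subset A^*(C_l)$ be the subring generated by the diagonal divisors $[q_i=q_j]$ and the cotangent classes at $q_0,\dots,q_l$. Its elements push forward to polynomials in the κ and ψ classes. It contains the Chern classes of $\widehat{\mathcal E}$, as one sees by building up $D$ one point at a time. It remains to show that $j^*[\widehat Q]\in R$.

**Step 2: basic subvarieties.** For each coincidence pattern $\tau$ of $q_0,\dots,q_l$, let $\Delta_\tau\subset C_l$ be the corresponding irreducible, locally closed stratum. Jets of local coordinates at the distinct points, of sufficiently high order, form a principal bundle over $\Delta_\tau$. Its structure group $H_\tau$ is connected and solvable. The restriction of $\mathbf P$ to $\Delta_\tau$ is the bundle associated with $\mathbb P(E_\tau)$, for a linear representation $E_\tau$ of $H_\tau$.

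An irreducible $H_\tau$-stable closed subset $Q\subset\mathbb P(E_\tau)$ defines a subbundle over $\Delta_\tau$. Call its closure $Z\subset\mathbf P$ *basic*. For example, $\widehat Q$ is basic.

The part of a basic $Z$ lying outside $\operatorname{pr}^{-1}(\Delta_\tau)$ is a finite union of basic varieties. To see this, take a point of another stratum $\Delta_{\tau'}$. Choose relative analytic coordinates centred at its distinct points and vanishing along any marked sections through them. In these coordinates, $Z$ is the closure of a set whose description depends only on $\tau$, $Q$ and $\tau'$. So the fibre of $Z$ is the same closed subset of $\mathbb P(E_{\tau'})$ for every point of $\Delta_{\tau'}$ and every choice of coordinates. This subset is therefore $H_{\tau'}$-stable. Its irreducible components are stable too, since $H_{\tau'}$ is connected.

**Step 3: induction.** We show by induction on $i$ that
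$$\operatorname{pr}_*(\theta^i\cdot[Z])\in R\quad\text{for every basic }Z.$$
For $i=0$, the pushforward is $0$ or $[\overline{\Delta}_\tau]$, and both lie in $R$.

By the Lie–Kolchin theorem, there is a nonzero semi-invariant linear form on the linear span of $Q$. Over $\Delta_\tau$ it gives a nonzero section of $\mathcal O(1)\otimes\operatorname{pr}^*\mathcal L$ on $Z$, where $\mathcal L$ is a product of powers of cotangent lines. Regard it as a rational section on all of $Z$. Over $\Delta_\tau$, its zeros come from an $H_\tau$-stable subset of $Q$. By Step 2, the other components of its divisor are basic as well. Thus
$$\theta\cdot[Z]=-c_1(\mathcal L)\cdot[Z]+\sum_a n_a[Z_a],\qquad Z_a\text{ basic}.$$
This completes the induction.

By the projective bundle formula, $[\widehat Q]$ is a polynomial in $\theta$ with coefficients in $R$. Since $j^*\theta=0$, we get $j^*[\widehat Q]\in R$. ∎

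**Proof of Theorem 1(a).** By Proposition 10 with $V=\overline M$, the class $\gamma$ of the universal family over $\mathcal P$ has the form $\sum_L\mu_L\times z_L$. Pull back to $S$. By Propositions 5 and 11, the graph of $\iota^h$ has class $\sum_L P_L\times z_L$ on $S\times\overline M$, with $P_L\in\Lambda_n$.

Since $S\to M^1_{g,n}$ is a torsor under a vector bundle, the same identity holds on $M^1_{g,n}\times\overline M$. Letting the graph act as a correspondence gives
$$(\iota^h\times 1)^*\alpha=\sum_LP_L\times\operatorname{pr}_{V*}(z_L\cdot\alpha)\qquad\text{for }\alpha\in A^*(\overline M\times V).$$
So the image of $s^h$ lies in the image of $\Theta_g$. The reverse inclusion follows from $s^h\Theta_{g+h}=\Theta_g$. ∎

## 6. Independence

Independence in cohomology does not suffice for Theorem 1(b), because $A^*(V)$ may contain homologically trivial classes. We construct dual algebraic cycles instead.

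Call $z\in A_k(\overline M_{g,n+1})$ *closed* if $\psi_0z=0$ and $\xi_\Gamma^*z=0$ for every graph $\Gamma$ with an edge. By the projection formula, the map $\alpha\mapsto\operatorname{pr}_{V*}(z\cdot\alpha)$ then descends to $A^*(M^1_{g,n}\times V)$.

The excess intersection formula gives the following criterion. Suppose a class $c$ on $\overline M_\Gamma$ pulls back to zero on every boundary stratum of $\overline M_\Gamma$. Suppose also that it is killed by $\psi_0$, and by $\psi+\psi'$ for every edge of $\Gamma$. Then $\xi_{\Gamma*}c$ is closed.

In particular, $\iota_*$ preserves closed cycles. We can also form a *product* of closed cycles, by attaching their points $p_0$ to a fixed smooth pointed curve of genus one that carries the new $p_0$.

We use three known facts. Write $\langle\alpha\rangle=\int_{\overline M_g}\alpha\,\lambda_g\lambda_{g-1}$.

* The class $\lambda_g\lambda_{g-1}$ pulls back to zero on every boundary stratum of $\overline M_{g,1}$ [Fa; FP, §0.4].
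* For $g\ge3$, we have $\langle\kappa_{g-2}\rangle\ne0$ and $\langle\kappa_1\kappa_{g-3}\rangle=\frac43g(g-2)\langle\kappa_{g-2}\rangle$. The first statement is in [Fa]. The second is a case of Faber's intersection number formula, proved in [GeP, Gi].
* A tautological zero-cycle of degree zero on $\overline M_{g,n}$ is rationally equivalent to zero [GV].

**Lemma 12.** *For every $k\ge0$ there are a genus $g_k$ and closed $k$-cycles $z_k$ on $\overline M_{g_k,1}$ and $y_k$ on $\overline M_{g_k,2}$ with*
$$\int_{z_k}\kappa_k=\int_{y_k}\psi_1^k\ne0.$$

*Proof.* Given $z_k$, put $y_k=\psi_1\pi^*z_k$, where $\pi$ forgets $p_1$. This is closed, because $\psi_1$ vanishes on the divisor $\psi_0-\pi^*\psi_0$ where $p_0$ and $p_1$ collide, and every other boundary divisor maps to the boundary. It has the stated integral.

We construct $z_k$ by induction, starting with a point $z_0$ of $\overline M_{1,1}$. For $k\ge1$, put $g=k+2$ and $a=\frac43g(g-2)$. Let $\pi:\overline M_{g,1}\to\overline M_g$ be the forgetful map, and set
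$$w=\lambda_g\lambda_{g-1}(a\psi-\pi^*\kappa_1)\in A_k(\overline M_{g,1}).$$
The zero-cycle $\psi^kw$ has degree $a\langle\kappa_{g-2}\rangle-\langle\kappa_1\kappa_{g-3}\rangle=0$, so it vanishes in Chow. Since $\kappa_k=\pi^*\kappa_k+\psi^k$, we have
$$\int_w\kappa_k=a(2g-2)\langle\kappa_{g-2}\rangle\ne0.$$

On $\overline M_{g,1}\times\overline M_{g_{k-1},2}$ consider the $k$-cycle
$$c=\sum_{j=0}^{k-1}(-1)^j\,\psi^jw\times\psi_1^{k-1-j}y_{k-1}.$$
The sum for $(\psi+\psi_1)c$ telescopes, giving
$$(\psi+\psi_1)c=w\times\psi_1^ky_{k-1}+(-1)^{k-1}\psi^kw\times y_{k-1}=0.$$
Let $z_k$ be the pushforward of $c$ under the map gluing the marked point of the first factor to $p_1$. It is closed by the criterion. By additivity of $\kappa_k$,
$$\int_{z_k}\kappa_k=\int_w\kappa_k\cdot\int_{y_{k-1}}\psi_1^{k-1}\ne0.\qquad∎$$

**Proof of Theorem 1(b).** To a monomial $\kappa_{a_1}\cdots\kappa_{a_m}\psi_1^{b_1}\cdots\psi_n^{b_n}$ associate the product of $z_{a_1},\dots,z_{a_m},y_{b_1},\dots,y_{b_n}$. Use $\iota_*$ to place all these cycles, for monomials of degree at most $k$, in any one sufficiently large genus.

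Pair the cycle indexed by $(a,b)$ with the monomial of the same degree indexed by $(a',b')$. For dimension reasons, the pairing vanishes unless $b'_i\le b_i$ for all $i$. If $b'=b$, it vanishes unless the partition $a'$ refines $a$. For $(a',b')=(a,b)$ it is nonzero by Lemma 12. So in each degree the pairing matrix is triangular and invertible.

Now suppose $\sum_P P\times v_P=0$ on $M^1_{g,n}\times V$, where $P$ runs over monomials of degree at most $k$. A closed $j$-cycle $z$ gives
$$\sum_{\deg P=j}\Big(\int_zP\Big)v_P=0\quad\text{in }A^*(V).$$
Hence every $v_P$ vanishes. ∎

## 7. Semisimple Chow field theories

We follow the definitions of [P]. A Chow field theory on a finite-dimensional vector space $\mathsf H$, with a nondegenerate symmetric form $\eta$, is a system of symmetric tensors
$$\Omega_{g,n}\in A^*(\overline M_{g,n})\otimes(\mathsf H^*)^{\otimes n}$$
whose pullbacks under gluing maps are given by contraction with $\eta^{-1}$. A unit is a vector $\mathbf 1$ such that inserting $\mathbf 1$ is pullback by the forgetful map and $\Omega_{0,3}(v,w,\mathbf 1)=\eta(v,w)$. The theory is semisimple if the algebra structure on $\mathsf H$ defined by $\Omega_{0,3}$ is semisimple. Coefficients may lie in any subfield of $\mathbb C$.

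**Proof of Theorem 3.** By Teleman's theorem [T; P, §1.3], there is a unique symplectic $R$ such that $\Omega=R.\omega$ in cohomology. The formula for $R.\omega$ defines a Chow field theory $\Omega'$ with unit [P, §1.4]. The difference $\Delta=\Omega-\Omega'$ is homologically trivial. We must show that it is zero.

Let $\mathsf a\in\mathsf H$ be the image of $\eta^{-1}$ under multiplication. It is invertible by semisimplicity. The gluing axiom gives
$$\iota^*\Omega_{g+1,n+1}(v_0,v_1,\dots,v_n)=\Omega_{g,n+1}(\mathsf av_0,v_1,\dots,v_n),\tag{6}$$
and likewise for $\Omega'$ and $\Delta$. So each value of these tensors is pulled back from a value in arbitrarily high genus. By Theorem 1(a), their restrictions to $M^1_{g,n}$ lie in the image of $\Lambda_n$.

**The stratification.** Let $\overline M^1_{g,n}$ be the bundle of nonzero tangent vectors at $p_0$ over $\overline M_{g,n+1}$. The *main vertex* $\star$ of a dual graph is the one carrying $p_0$. The *star* of a curve is obtained from its dual graph by contracting all edges not incident to $\star$. For a star $\Gamma$, put
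$$V_\Gamma=\prod_{w\ne\star}\overline M_w,\qquad \operatorname{depth}\Gamma=\#\{\text{edges}\}+\dim V_\Gamma=\dim\overline M_{g,n+1}-\dim\overline M_\star.$$

Degenerating the main vertex increases the depth. So the locus $U_r\subset\overline M^1_{g,n}$ of depth at most $r$ is open, and $U_0=M^1_{g,n}$. The closed subset $U_r\setminus U_{r-1}$ of $U_r$ is the disjoint union of the smooth substacks
$$[(M^1_\star\times V_\Gamma)/\operatorname{Aut}\Gamma],\qquad\operatorname{depth}\Gamma=r.$$
Their normal bundles have Euler classes $\mathrm{eu}_\Gamma=\prod_{\text{edges}}(-\psi-\psi')$.

The operation $\Gamma\mapsto\Gamma^-$ preserves depth. By (1), $s$ therefore descends to the groups $A^*(U_r)$. For fixed $n,r$ and large $g$, this operation is a bijection between the finite sets of stars of depth $r$ in genera $g+1$ and $g$.

We prove the following two statements, for all $g$ and $n\ge0$, by induction on $r$.

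* $(\mathrm A_r)$ The tensor $\Delta_{g,n+1}$ vanishes on $U_r$.
* $(\mathrm B_r)$ If $\dim\overline M_{g,n+1}<r$, then $\Delta_{g,n+1}=0$.

By (6), it suffices to prove $(\mathrm A_r)$ in codimensions at most $k$, for each $k$ and all $g$ large in terms of $n,r,k$.

**The case $r=0$.** Statement $(\mathrm B_0)$ is empty. On $U_0$, each value of $\Delta$ is given by a polynomial in $\Lambda_n$. Since $\Delta$ is homologically trivial, this polynomial pairs to zero with every closed cycle. By §6 it vanishes in degrees at most $k$ when $g$ is large. This proves $(\mathrm A_0)$.

**The inductive step.** Fix $k\ge r\geq 1$, discard all terms of codimension greater than $k$, and take $g$ large. By $(\mathrm A_{r-1})$ and excision,
$$\Delta_{g,n+1}|_{U_r}=\sum_{\operatorname{depth}\Gamma=r}\xi_{\Gamma*}\beta_\Gamma.$$
Write $\Lambda_\star$ for the polynomial ring of κ and ψ classes of $M^1_\star$. We may obtain the expression above by applying $s^h$ to one in genus $g+h$. By (1), (6) and Theorem 1(a), we may therefore take the values of $\beta_\Gamma$ in $\Lambda_\star\otimes A^*(V_\Gamma)$. By averaging, we may also take them invariant under $\operatorname{Aut}\Gamma$.

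Pull back to $M^1_\star\times V_\Gamma$. By $(\mathrm A_0)$, the theories $\Omega$ and $\Omega'$ agree on $M^1_\star$. The gluing axiom and the self-intersection formula give
$$\Omega_\star\cdot\Big(\bigotimes_{w\ne\star}\Omega_w-\bigotimes_{w\ne\star}\Omega'_w\Big)=|\operatorname{Aut}\Gamma|\ \mathrm{eu}_\Gamma\,\beta_\Gamma,\tag{7}$$
where the dot denotes contraction along the edges. The main vertex has large genus. So by Theorem 1(b), equation (7) holds in degrees at most $k$ in the polynomial ring $\Lambda_\star\otimes A^*(V_\Gamma)$.

First we prove $(\mathrm B_r)$. Let $\overline M_w$ be a moduli space of dimension $r-1$ with $n+1$ markings. Take the star with one edge, joining $w$ to a main vertex whose only leg is $p_0$. It has depth $r$. Let $\psi$ and $\psi'$ be the cotangent classes at the node, on $w$ and $\star$ respectively. Then (7) reads
$$\Delta_w(\Psi v_0,v_1,\dots,v_n)=-(\psi+\psi')\beta_\Gamma.$$
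Here $\Psi\in\operatorname{End}(\mathsf H)\otimes\Lambda_\star$ has as its constant term multiplication by a power of $\mathsf a$.

Set the κ variables of $\Lambda_\star$ equal to zero and substitute $\psi'=-\psi$. The right side vanishes, and $\Psi$ becomes an invertible matrix over $A^*(\overline M_w)$. Hence $\Delta_w=0$. Together with $(\mathrm B_{r-1})$, this proves $(\mathrm B_r)$.

Now let $\Gamma$ be any star of depth $r$. Every $\overline M_w$ with $w\ne\star$ has dimension less than $r$, so the left side of (7) vanishes by $(\mathrm B_r)$. Up to sign, each factor of $\mathrm{eu}_\Gamma$ is monic in a ψ variable of $\Lambda_\star$. So $\mathrm{eu}_\Gamma$ is not a zero divisor. It follows that $\beta_\Gamma$ vanishes in all degrees contributing to codimension at most $k$. This proves $(\mathrm A_r)$ and completes the induction.

The statements $(\mathrm B_r)$ show that $\Delta_{g,n}=0$ for all $n\ge1$. Finally, $\pi^*\Delta_{g,0}=\Delta_{g,1}(\mathbf 1)=0$, and pullback by the forgetful map $\pi$ is injective. So $\Delta=0$. ∎
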